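\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,geometry,enumerate,hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Ohat}{\widehat{\mathcal{O}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\inv}{\operatorname{inv}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{propn}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}

\begin{document}

\title{Sufficiency of a transcendental Brauer--Manin obstruction on a K3 surface}
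\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Skorobogatov has conjectured that the rational points of a K3 surface over a number field are dense in its Brauer--Manin set. We prove this, unconditionally, for the Kummer surface $z^2=(x_0^3+2)(x_1^3+2)$ over $\Q(\sqrt{-3})$. Weak approximation fails on this surface, although all of its algebraic Brauer classes are constant. We show that two transcendental classes of order $3$ cut out exactly the closure of the rational points in the adelic points.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth, projective and geometrically integral variety over a number field $k$. By class field theory, the closure $\overline{X(k)}$ of the rational points in $X(\A_k)$ is contained in the Brauer--Manin set $X(\A_k)^{\Br}$. For K3 surfaces no further constraint is expected.

\begin{conj}[Skorobogatov \cite{Sko}]\label{conj}
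If $X$ is a K3 surface over a number field $k$, then $\overline{X(k)}=X(\A_k)^{\Br}$.
\end{conj}

Many K3 surfaces are known on which a transcendental Brauer class, that is, one which survives over $\overline{k}$, obstructs weak approximation \cite{Wit,HVV,IS,Newton}. These results exclude certain adelic points from $\overline{X(k)}$. They leave open whether all of the remaining adelic points can be approximated. In this paper we prove that they can for one such surface.

From now on $k=\Q(\omega)$, where $\omega$ is a primitive cube root of unity.

\begin{thm}\label{thm:main}
Let $X$ be the K3 surface over $k$ birational to
\[
z^2=(x_0^3+2)(x_1^3+2)\,.
\]
Then $\emptyset\ne\overline{X(k)}=X(\A_k)^{\Br}\ne X(\A_k)$.
\end{thm}

The algebraic Brauer group of $X$ consists of constant classes by \cite[Proposition 1.4(ii)]{SZ}, so the obstruction is transcendental. It was found by Newton \cite{Newton}, who studied the same surface over $\Q$. To our knowledge, Conjecture~\ref{conj} has not previously been proved for any K3 surface whose Brauer--Manin set is neither empty nor the whole adelic space.

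The closure can be described explicitly. Put $\OO=\Z[\omega]$ and $\lambda=\omega-\omega^2$, so that $\lambda^2=-3$. We also write $\lambda$ for the place of $k$ above $3$. The elliptic curve
\[
E:\ 2y^2=x^3+2
\]
has complex multiplication by $\OO$, with $\omega(x,y)=(\omega x,y)$. Let $Y=(E\times E)/\{\pm1\}$, and write $[P,Q]$ for the image in $Y$ of a pair $(P,Q)$. The affine surface in Theorem~\ref{thm:main} is the open subset of $Y$ where $P=(x_0,y_0)$ and $Q=(x_1,y_1)$ are both nonzero, with $z=2y_0y_1$. The surface $X$ is the minimal resolution of $Y$.

We will see that $M:=E(k_\lambda)$ is isomorphic to $\OO_\lambda\oplus\OO/3$ as an $\OO_\lambda$-module. Its second exterior power is therefore isomorphic to $\OO/3$. Define
\[
\Sigma:=Y(k_\lambda)\setminus\{\,[P,Q] : P,Q\in M,\ P\wedge Q\ne0\,\}\,.
\]

\begin{thm}\label{thm:explicit}
For an adelic point $(\mathbf{x}_v)\in X(\A_k)$, the following conditions are equivalent.
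\begin{enumerate}[(a)]
\item It lies in $\overline{X(k)}$.
\item It lies in $X(\A_k)^{\Br}$.
\item The image of $\mathbf{x}_\lambda$ in $Y(k_\lambda)$ lies in $\Sigma$.
\end{enumerate}
\end{thm}

Here $X(\A_k)$ includes the factor $X(\C)$ with its usual topology.

\begin{rem}
We do not prove Conjecture~\ref{conj} for Newton's surface over $\Q$, nor for $X$ over proper extensions of $k$. The argument needs the local points of every quadratic twist of $E$, at every finite place other than $\lambda$, to be topologically generated by one element over the endomorphism ring. This is why the ground field is the field of complex multiplication.
\end{rem}

Much of the earlier evidence for Conjecture~\ref{conj} concerns the existence of a rational point. For certain Kummer surfaces this was proved in \cite{SSD,HS} assuming finiteness of Tate--Shafarevich groups; see \cite{CTS26} for recent unconditional versions over $\Q$. Density of the rational points in $X(\Q_p)$ for particular surfaces and primes was obtained by Swinnerton-Dyer \cite{SD} and Pannekoek \cite{Pan}, and is studied further in \cite{KNS}. Corvaja and Zannier \cite{CZ} proved the Hilbert property for a diagonal quartic. Over global fields of characteristic $2$, Valloni \cite{Val} has shown that the analogue of the conjecture fails for a supersingular K3 surface.

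Our proof uses two kinds of self-maps of $Y$. Matrices over $\OO$ give rational curves $P\mapsto[\alpha P,\beta P]$, which we call lines. In Section~\ref{sec:local} we show that their local points are dense at every finite place other than $\lambda$, and we deduce the Brauer--Manin condition from this. Procyclic groups of local points were used in a similar way by Pannekoek \cite{Pan}; for related results over finite fields see \cite{Len,BT05}. The other self-maps are the multiplications in an elliptic fibration, which Bogomolov and Tschinkel \cite{BT00} used to prove Zariski density. In Section~\ref{sec:lines} we apply them near a multiplicative fibre to change one component of an adelic point while keeping the others fixed. At $\lambda$ the lines miss a nonempty open subset of $\Sigma$. In Section~\ref{sec:three} we reduce this missing part to four submodules of $M$ and reach each of them by an explicit multiplication.

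\section{Local points and Brauer classes}\label{sec:local}

The aim of this section is the implication (b)$\,\Rightarrow\,$(c) of Theorem~\ref{thm:explicit}.

\subsection{Local points on quadratic twists}

For a field $L\supset k$ and $d\in L^\times/L^{\times2}$, let $E^d(L)$ consist of the origin and the points of $E(\overline L)$ with $x\in L$ and $y\in\sqrt d\,L$. This is an $\OO$-module, isomorphic to the group of $L$-points of the quadratic twist of $E$ by $d$. Every point of $Y(L)$ has the form $[P,Q]$ with $P,Q\in E^d(L)$ for some $d$, and $d$ is unique unless $2P=2Q=0$.

Let $v$ be a finite place. The group $E^d(k_v)$ is profinite, so it is a module over $\Ohat=\prod_{w\nmid\infty}\OO_w$. The map
\begin{equation}\label{eq:quot}
\coprod_d E^d(k_v)^2\longrightarrow Y(k_v)
\end{equation}
is a continuous surjection of compact Hausdorff spaces, hence a quotient map. So the multiplicative monoid $\Mat_2(\Ohat)$ acts continuously on $Y(k_v)$. The dense submonoid $\Mat_2(\OO)$ acts through $k$-morphisms $Y\to Y$.

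\begin{lemma}\label{lem:cyclic}
There is an isomorphism of $\Ohat$-modules $E^d(k_v)\simeq\OO_v\oplus\OO/\mathfrak a$ for some nonzero ideal $\mathfrak a$. This module is cyclic unless $v=\lambda$ and $d=1$.
\end{lemma}

\begin{proof}
The automorphism $\omega$ multiplies $dx/y$ by $\omega$. Hence the logarithm identifies a submodule of finite index with $\OO_v$. The torsion submodule is finite and embeds in $E(\overline{k_v})_{\rm tors}\simeq k/\OO$, so it is cyclic. This gives the isomorphism. The module is cyclic if it has no nonzero point killed by a generator $\pi$ of the prime ideal of $v$.

For $v=\lambda$ and $d\ne1$ there is no such point, because the nonzero points of $E[\lambda]$ are $(0,\pm1)$. Suppose that $v\ne\lambda$. The curve $E$ is isomorphic to $y^2+y=x^3$, which has good reduction at $v$. The reduction of the isogeny $\pi$ is inseparable. It is purely inseparable, since either its degree is prime, or $v$ is inert and the reduction is supersingular. So $E[\pi]$ lies in the formal group, and the power series $[\pi](T)/T$ has constant term $\pi$ and Weierstrass degree $N(\pi)-1\ge3$. By Eisenstein's criterion, no nonzero point of $E[\pi]$ is defined over an extension of $k_v$ of degree at most $2$.
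\end{proof}

We turn to the remaining module $M=E(k_\lambda)$. Let $\ord$ be the valuation on $k_\lambda$ with $\ord(\lambda)=1$. For $n\ge1$, let $M_n\subset M$ be the submodule consisting of the origin and the points with $\ord(x)\le-2n$. The parameter $T=x/y$ of the formal group maps $M_n$ bijectively onto $\lambda^n\OO_\lambda$. Let $e\in M_1$ be the point with $T(e)=-\lambda$, and put
\[
\tau=(-2,\lambda)\in E(k),\qquad h=\tfrac12(y+\lambda x+\lambda)\,.
\]
The identity $x^3+2+6(x+1)^2=(x+2)^3$ shows that $h$ has divisor $3(\tau)-3(0)$. Thus $\tau$ has order $3$. As $\tau\notin E[\lambda]$, we have $E[3]=\OO\tau\simeq\OO/3$.

\begin{lemma}\label{lem:M}
We have $M=\OO_\lambda e\oplus\OO\tau$, and $M_n$ is freely generated over $\OO_\lambda$ by $\lambda^{n-1}e$. Moreover, let $P=(x,y)$ and $P'=(x',y')$ be points of $M$ with $y/y'\equiv1\bmod\lambda$, and let $n\ge1$.
\begin{enumerate}[(1)]
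\item If $x\equiv x'\equiv0\bmod\lambda$, then $P-P'\in M_n$ if and only if $\ord(x-x')\ge n$.
\item If $x\equiv x'\equiv\omega^j\bmod\lambda^2$ for some $j$, then $P-P'\in M_n$ if and only if $\ord(x-x')\ge n+1$.
\end{enumerate}
Every $x\in\OO_\lambda$ satisfying the congruence in \textup{(1)} or \textup{(2)} is the abscissa of a point of $M$.
\end{lemma}

\begin{proof}
Since $T$ is an odd function, the formal group law has no quadratic terms. Also $T(\omega P)=\omega T(P)$. So $T(\lambda P)\equiv\lambda T(P)\bmod\lambda^{3n}$ for $P\in M_n$, and $\lambda$ maps $M_n\setminus M_{n+1}$ into $M_{n+1}\setminus M_{n+2}$. Each quotient $M_n/M_{n+1}$ has order $3$, so the description of $M_n$ follows.

Now let $x\in\OO_\lambda$. If $x\equiv-1\bmod\lambda$, then $(x^3+2)/2$ is not a square. If $x\equiv0\bmod\lambda$, it has square roots $y\equiv\pm1\bmod\lambda$. Otherwise $x\equiv\omega^j\bmod\lambda^2$ for some $j$. In that case $(x^3+2)/2\equiv-3\bmod 9$, and there are square roots $y\equiv\pm\lambda\bmod\lambda^2$. This divides $M\setminus M_1$ into eight classes, each of which contains one nonzero point of $E[3]$. Statements (1) and (2) follow from the formula
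\[
x(P-P')=2\left(\frac{y+y'}{x-x'}\right)^2-x-x'\,,
\]
in which $\ord(y+y')$ is $0$ in case (1) and $1$ in case (2). Taking $n=1$ gives $M=M_1+E[3]$. The sum is direct because $M_1$ is torsion free.
\end{proof}

\begin{defn}
A \emph{line} is the image of a morphism $\PP^1=E/\{\pm1\}\to Y$ given by $P\mapsto[\alpha P,\beta P]$, where $\alpha,\beta\in\OO$ are not both zero. For a finite place $v$ we put
\[
Z_v:=\{\,[\alpha P,\beta P] : \alpha,\beta\in\Ohat,\ P\in E^d(k_v)\text{ for some }d\,\}\subset Y(k_v)\,.
\]
\end{defn}

Every point of $Z_v$ is a limit of images of points of $\PP^1(k_v)$ under the morphisms defining the lines. By Lemma~\ref{lem:cyclic},
\begin{equation}\label{eq:Z}
Z_v=Y(k_v)\ \text{ for }v\ne\lambda\,,\qquad
\Sigma=Z_\lambda\cup\{\,[P,Q] : P,Q\in M,\ P\wedge Q=0\,\}\,.
\end{equation}

\subsection{Two classes of order three}

Adjoining a cube root of $h$ defines a class $\chi\in H^1(E,\mu_3)$. It is trivial at the origin, where $hT^3$ takes the value $1$. For each field $L\supset k$, evaluation of $\chi$ is the descent homomorphism $E(L)\to L^\times/L^{\times3}$, given by $P\mapsto h(P)$ for $P\ne0,\tau$ \cite[Theorem X.1.1]{AEC}. Identify $\mu_3$ with $\Z/3$ using $\omega$, and let $p_1,p_2$ be the projections of $E\times E$. As in \cite[Section 3]{SZ}, the cup products
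\[
p_1^*\chi\cup(\omega^i\circ p_2)^*\chi\qquad(i=0,1)
\]
give elements of $\Br(E\times E)[3]$.

Let $A'$ be the blow-up of $E\times E$ in its $2$-torsion subscheme. The natural morphism $A'\to X$ is finite and flat of degree $2$. It has a corestriction map $\Br(A')\to\Br(X)$, which commutes with base change \cite[Section 3.8]{CTS}. Let $\cA_0,\cA_1\in\Br(X)[3]$ be the corestrictions of the pullbacks of the two cup products.

\begin{propn}\label{prop:brauer}
The classes $\cA_0$ and $\cA_1$ vanish on $X(k_v)$ for all $v\ne\lambda$. They both vanish at a point of $X(k_\lambda)$ if and only if its image in $Y(k_\lambda)$ lies in $\Sigma$.
\end{propn}

\begin{proof}
Let $G\subset X$ be the exceptional curve above the origin, and let $L\supset k$ be a field. The fibre of $A'\to X$ above a point of $G(L)$ is a local Artinian scheme with residue field $L$, supported above the origin of $E\times E$. Both cup products vanish on this fibre, so $\cA_0$ and $\cA_1$ vanish on $G(L)$.

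The morphism defining a line lifts to a morphism $\PP^1\to X$ sending $\infty$ into $G(k)$. Since $\Br(\PP^1)=\Br(k)$, the pullback of $\cA_i$ along it is zero. By continuity, $\cA_i$ vanishes at every point of $X(k_v)$ which lies above $Z_v$ and outside the exceptional curves. For finite $v\ne\lambda$ such points are dense in $X(k_v)$, by \eqref{eq:Z}. The infinite place is complex, so the first assertion follows.

Since $M$ has no $2$-torsion, every $k_\lambda$-point of the exceptional locus lies on $G$. It therefore remains to consider the points $[P,Q]$ with $(P,Q)\in M^2$ nonzero. The fibre of $A'\to X$ above such a point is $\{\pm(P,Q)\}$, so
\[
\inv_\lambda\cA_i([P,Q])=2\langle P,\omega^iQ\rangle\,,\qquad\text{where }\ \langle P,Q\rangle:=\inv_\lambda\bigl(\chi(P)\cup\chi(Q)\bigr)\in\tfrac13\Z/\Z\,.
\]
The pairing $\langle\,,\rangle$ is biadditive, and we have just shown that $\langle\alpha P,\beta P\rangle=0$ for $\alpha,\beta\in\OO_\lambda$. Replacing $P$ by $P+Q$ gives $\langle\alpha P,\beta Q\rangle=-\langle\alpha Q,\beta P\rangle$. Hence the pairing is skew-symmetric and satisfies $\langle\alpha P,Q\rangle=\langle P,\alpha Q\rangle$. It follows that $\langle P,Q\rangle=\psi(P\wedge Q)$ for an additive character $\psi$ of $\bigwedge^2M=(\OO/3)\,e\wedge\tau$.

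We claim that $\psi(\lambda e\wedge\tau)=\langle e,\lambda\tau\rangle$ is nonzero. We have $\lambda\tau=\pm(0,1)$ and $h(0,1)=-\omega^2$. On the other hand,
\[
h=T^{-3}(1-y^{-2})(1+\lambda T+\lambda y^{-1})\,.
\]
At $e$ we have $\lambda T=3$ and $\ord(y)=-3$. Units congruent to $1$ modulo $\lambda^4$ are cubes, so $\chi(e)$ is the class of $4$. The claim therefore says that the cubic Hilbert symbol $(2,\omega)_\lambda$ is nontrivial. This symbol is trivial at all places other than $2$ and $\lambda$, and it is nontrivial at $2$ because $\omega$ is not a cube in $\F_4$. The claim follows from the product formula.

Both classes vanish at $[P,Q]$ exactly when $\psi$ vanishes on the submodule generated by $P\wedge Q$. Every nonzero submodule of $\bigwedge^2M$ contains $\lambda e\wedge\tau$. So this happens exactly when $P\wedge Q=0$.
\end{proof}

\section{Simultaneous approximation on different lines}\label{sec:lines}

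Fix a finite set $S$ of finite places containing $\lambda$, and put $S'=S\setminus\{\lambda\}$. Let $\cR$ be the closure of $Y(k)$ in $\prod_{v\in S}Y(k_v)$. It is stable under the diagonal action of $\Mat_2(\OO)$, and so under that of $\Mat_2(\Ohat)$.

Weak approximation on $\PP^1$ allows us to approximate local points that all come from a single line. The next result allows a different line at each place.

\begin{thm}\label{thm:lines}
We have $Z_\lambda\times\prod_{v\in S'}Y(k_v)\subset\cR$.
\end{thm}

The proof is given at the end of the section, after we have described the elliptic fibration it uses.

\subsection{An elliptic fibration}

The fibration sends $[P,Q]$ to the point where the chord through $P$ and $Q$ meets the $x$-axis. To write it down, let $t$ be a parameter with $t(1+t^3)(1+2t^3)\ne0$, and put
\[
\kappa=1+2t^3\,,\qquad\epsilon=\frac{\kappa^2-1}{27}=\frac{4t^3(1+t^3)}{27}\,.
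\]
Let $C_t$ be the smooth projective plane cubic with affine equation
\begin{equation}\label{eq:cubic}
\xi^3+\eta^3-\xi\eta=\epsilon\,.
\end{equation}
The projective transformation $\xi=-(a+b)/(1+3a)$, $\eta=b/(1+3a)$ turns this equation into
\begin{equation}\label{eq:weier}
b^2+ab=a^3+\epsilon(1+3a)^3\,.
\end{equation}
We take the point at infinity of \eqref{eq:weier} as the origin of $C_t$. It is the flex $(1:-1:0)$ of \eqref{eq:cubic}. For $j\in\Z/3$ define
\begin{equation}\label{eq:coords}
W_j=1+3\omega^j\xi+3\omega^{2j}\eta\,,\qquad x_j=\frac1t\left(1-\frac{\kappa}{W_j}\right),\qquad z=(x_0^3+2)\,\frac{W_0}{W_1}\,.
\end{equation}
Then $W_0+W_1+W_2=3$, and \eqref{eq:cubic} is equivalent to $W_0W_1W_2=\kappa^2$. Let $V$ be the irreducible surface consisting of the solutions $(t,\xi,\eta)$ of \eqref{eq:cubic} with $t$ as above and $x_0^3+2\ne0$.

\begin{lemma}\label{lem:V}
The functions $x_0,x_1,z$ define an open immersion $V\to Y$. If $t\in k_v$ is fixed and a point of $V(k_v)$ tends to the origin of $C_t$, then its image tends to $[0,P]$, where $x(P)=1/t$.
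\end{lemma}

\begin{proof}
Put $s=1/t$. The second and third elementary symmetric functions of the three quantities $x_j-s=-s\kappa/W_j$ are $3s^2$ and $-(s^3+2)$. Expanding in powers of $x-s$, we get
\[
(x-x_0)(x-x_1)(x-x_2)=x^3+2-m(x-s)^2\,,\qquad m=x_0+x_1+x_2\,.
\]
On $V$ we have $m\ne0$. Choose $\mu$ with $2\mu^2=m$. The straight line $y=\mu(x-s)$ meets $E$ in the points $P_j=(x_j,y_j)$, counted with multiplicity, where $y_j=\mu(x_j-s)$. We have
\begin{equation}\label{eq:ratio}
y_1/y_0=W_0/W_1\,,
\end{equation}
so $z=2y_0y_1$, and $(x_0,x_1,z)$ is the point $[P_0,P_1]$ of $Y$. This point determines the chord up to reflection in the $x$-axis. Hence it determines $s$, all the $x_j$ and all the $W_j$. So $V\to Y$ is injective on geometric points, and therefore birational. As $Y$ is normal, it is an open immersion by Zariski's main theorem.

At the origin of $C_t$, the function $W_0=1/(1+3a)$ has a zero and $W_1$ has a pole. So $(x_0,x_1)$ tends to $(\infty,s)$. The only point above $(\infty,s)$ under the finite morphism $Y\to\PP^1\times\PP^1$ is $[0,P]$.
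\end{proof}

We identify $V$ with its image in $Y$. It follows from \eqref{eq:quot} that $V(k_v)$ is dense in $Y(k_v)$. For a nonzero integer $n$, multiplication by $n$ on the curves $C_t$ gives a rational map $[n]:V\dashrightarrow V$ over $k$. It is continuous and preserves rational points wherever it is defined. Hence
\begin{equation}\label{eq:mult}
\text{if }\mathbf y\in\cR\text{ and both }\mathbf y\text{ and }[n]\mathbf y\text{ lie in }\prod_{v\in S}V(k_v),\text{ then }[n]\mathbf y\in\cR\,.
\end{equation}

We need the Tate parametrisation of $C_t$ with an error term that is also valid at the places above $2$ and $3$.

\begin{lemma}\label{lem:tate}
Let $v$ be a finite place, and let $t\in k_v$ be such that $0<|\epsilon|<1$. There is $q\in k_v$ with $|q|=|\epsilon|$ and a group isomorphism $\phi_t:k_v^\times/q^{\Z}\to C_t(k_v)$ with the following property. For $|\epsilon|<|u|<1$, the point $\phi_t(u)$ is affine and its coordinates satisfy
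\[
\xi\equiv\frac{-u}{1-u^3}\,,\qquad\eta\equiv\frac{u^2}{1-u^3}\pmod{(\epsilon/u)\OO_v}\,.
\]
\end{lemma}

\begin{proof}
Multiplying $a$ and $b$ by the unit $1+27\epsilon$ turns \eqref{eq:weier} into an integral Weierstrass equation. This equation is congruent to $b^2+ab=a^3$ modulo $\epsilon$, and its discriminant is congruent to $-\epsilon$ modulo $\epsilon^2$. So it is minimal and has split multiplicative reduction. By Tate's theorem \cite[Theorems V.3.1 and V.5.3]{ATAEC}, $C_t$ is isomorphic over $k_v$ to a Tate curve
\[
b^2+ab=a^3+a_4(q)a+a_6(q)\,,\qquad|q|=|\epsilon|\,,\quad a_4(q),a_6(q)\in q\OO_v\,.
\]
For $|q|<|u|<1$, the series that uniformise this curve give
\begin{equation}\label{eq:series}
a\equiv\frac{u}{(1-u)^2}\,,\qquad b\equiv\frac{u^2}{(1-u)^3}\pmod{(q/u)\OO_v}\,.
\end{equation}

Both equations are minimal, so they differ by a substitution $(a,b)\mapsto(w^2a+r,\ w^3b+\sigma w^2a+r')$ with $w\in\OO_v^\times$ and $r,r',\sigma\in\OO_v$. Over the local ring $\OO_v/\epsilon$ this is an automorphism of the curve $b^2+ab=a^3$. The singular subscheme of that curve is defined by the ideal $(a,b)$, so $r\equiv r'\equiv0$. Comparing coefficients then gives $w\equiv1+2\sigma$ and $\sigma(\sigma+1)\equiv0$. Thus the automorphism is either the identity or the inversion. After composing with the inversion if necessary, \eqref{eq:series} holds for the coordinates in \eqref{eq:weier}. Substituting in the formulas for $\xi$ and $\eta$ gives the result.
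\end{proof}

\subsection{Separating the places}

For each $v\in S$ and each $d$, choose an open submodule $F_v^d\subset E^d(k_v)$ isomorphic to $\OO_v$, and put
\[
B_v:=\bigcup_d\{\,[P,Q] : P,Q\in F_v^d\,\}\,.
\]
This is an open neighbourhood of $[0,0]$ in $Y(k_v)$, because its preimage under \eqref{eq:quot} is open. It is stable under $\Mat_2(\Ohat)$, which acts on it through the factor $\Mat_2(\OO_v)$.

\begin{propn}\label{prop:spread}
Let $v\in S$, and let $\Omega$ be an open subset of $\prod_{w\in S\setminus\{v\}}Y(k_w)$. If $B_v\times\Omega\subset\cR$, then $Z_v\times\Omega\subset\cR$.
\end{propn}

\begin{proof}
The ring $\Ohat$ is a product of discrete valuation rings, so every vector in $\Ohat^2$ is a multiple of a unimodular vector. Hence every point of $Z_v$ has the form $g[P,\omega P]$ with $g\in\GL_2(\Ohat)$. The hypothesis is preserved when $\Omega$ is replaced by $g^{-1}\Omega$. So it suffices to show that $([P,\omega P],\mathbf y)\in\cR$ for all $d$, all $P\in E^d(k_v)$ and all $\mathbf y\in\Omega$. Since $\cR$ is closed and $\Omega$ is open, we may assume that every component of $\mathbf y$ lies in $V$, and that $x(P)=-3c$ with $c\in k_v^\times$ and $x(P)^3+2\ne0$.

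Fix a uniformiser $u$ of $k_v$. Let $n=i!+1$ with $i\to\infty$, and put
\[
t=u^n/c\,,\qquad\mathbf b_n=\phi_t(u)\in C_t(k_v)\,.
\]
Then $t\to0$ and $\epsilon=O(t^3)$. By Lemma~\ref{lem:tate}, the value of $W_j-1$ at $\mathbf b_n$ tends to
\[
\frac{3\omega^ju(\omega^ju-1)}{1-u^3}\ne0\,.
\]
As $\kappa\to1$, it follows from \eqref{eq:coords} that $x_0$ and $x_1$ tend to infinity. Hence $\mathbf b_n\to[0,0]$ in $Y(k_v)$. For large $n$ we therefore have $\mathbf b_n\in B_v\cap V(k_v)$, and so $(\mathbf b_n,\mathbf y)\in\cR$.

Now $[n]\mathbf b_n=\phi_t(u^n)=\phi_t(ct)$. At this point Lemma~\ref{lem:tate} gives $\xi=-ct+O(t^2)$ and $\eta=O(t^2)$. Thus $W_j=1-3c\,\omega^jt+O(t^2)$, and
\[
x_0\to x(P)\,,\qquad x_1\to\omega\,x(P)\,,\qquad z\to x(P)^3+2\,.
\]
So $[n]\mathbf b_n$ lies in $V(k_v)$ for large $n$ and tends to $[P,\omega P]$.

Each component of $\mathbf y$ lies in a fixed profinite group, namely the group of $k_w$-points of its fibre. Since $n\to1$ in $\widehat\Z$, we have $[n]\mathbf y\to\mathbf y$. By \eqref{eq:mult}, the point $([n]\mathbf b_n,[n]\mathbf y)$ lies in $\cR$ for large $n$. Its limit is $([P,\omega P],\mathbf y)$.
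\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lines}]
For each $v\in S$, choose a class $d_v$ and a generator $P_v$ of $F_v^{d_v}$. Weak approximation on $\PP^1$ shows that $([0,P_v])_{v\in S}\in\cR$. Applying $\Mat_2(\Ohat)$ and varying the $d_v$, we get $\prod_{v\in S}B_v\subset\cR$.

Apply Proposition~\ref{prop:spread} at the places of $S'$, one after another. At each step $B_v$ is replaced by $Z_v=Y(k_v)$, so the product stays open. This gives $B_\lambda\times\prod_{v\in S'}Y(k_v)\subset\cR$. One further application, at $\lambda$, proves the theorem.
\end{proof}

\section{The place above three}\label{sec:three}

We keep the notation of Section~\ref{sec:lines}. The compact set $Z_\lambda$ is strictly smaller than $\Sigma$. For example, $\lambda e\wedge\lambda\tau=0$, but $\lambda e$ and $\lambda\tau$ do not lie in a cyclic submodule of $M$. The following theorem supplies the missing points.

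\begin{thm}\label{thm:Sigma}
We have $\Sigma\times\prod_{v\in S'}Y(k_v)\subset\cR$.
\end{thm}

\subsection{Reduction to four submodules}

For $P,Q\in M$, we call $\OO_\lambda P+\OO_\lambda Q$ the \emph{span} of $[P,Q]$. Consider the open submodules
\[
N_c:=\OO_\lambda(\tau+c\lambda e)+M_3\quad(c=0,\pm1)\,,\qquad N_\infty:=\lambda M=M_2\oplus E[\lambda]\,.
\]

\begin{lemma}\label{lem:four}
Let $P,Q\in M$ satisfy $P\wedge Q=0$. Then the span of $[P,Q]$ is cyclic or is contained in one of $N_0$, $N_1$, $N_{-1}$ and $N_\infty$.
\end{lemma}

\begin{proof}
Let $N$ be the span. By Lemma~\ref{lem:M}, it is generated by two elements $\alpha e+\alpha'\tau$ and $\beta\tau$, with $\beta\in\{0,1,\lambda\}$. The wedge product in $\bigwedge^2M$ of any two elements of $N$ is a multiple of $P\wedge Q$. So $3$ divides $\alpha\beta$.

If $\beta=0$, then $N$ is cyclic. If $3$ divides $\alpha$, then $N\subset N_0$. In the remaining case $\beta=\lambda$ and $\ord(\alpha)=1$, and we may arrange that $\alpha=\lambda$ and $\alpha'\in\{0,\pm1\}$. If $\alpha'=0$, then $N=N_\infty$. If $\alpha'=\pm1$, then $N\subset N_{\pm1}$, because $N_{\pm1}$ contains $\lambda(\tau\pm\lambda e)\pm3e=\lambda\tau$.
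\end{proof}

For each of these submodules it is enough to find one suitable local point.

\begin{lemma}\label{lem:onepoint}
Let $N\subset M$ be an open submodule. Suppose that there are a point $\mathbf b\in V(k_\lambda)\cap Z_\lambda$ and a nonzero integer $n$ such that $[n]\mathbf b$ lies in $V(k_\lambda)$ and has span $N$. Then
\[
\{\,[P,Q] : P,Q\in N\,\}\times\prod_{v\in S'}Y(k_v)\subset\cR\,.
\]
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:lines}, the point $(\mathbf b,(\mathbf b_v)_{v\in S'})$ lies in $\cR$ for every choice of $\mathbf b_v\in V(k_v)$. Let each $\mathbf b_v$ tend to the origin of some fibre, and apply \eqref{eq:mult} and Lemma~\ref{lem:V}. We find that
\[
\bigl([n]\mathbf b,\ ([0,P_v])_{v\in S'}\bigr)\in\cR
\]
whenever each $x(P_v)\in\PP^1(k_v)$ lies outside a certain finite set. Since $\cR$ is closed, the same holds for all choices of the $P_v$.

Take $P_v$ to be a generator of $F_v^{d_v}$. The monoid $\Mat_2(\Ohat)$ acts on the first component through $\Mat_2(\OO_\lambda)$, and on the component at $v$ through $\Mat_2(\OO_v)$. Varying the matrix and the $d_v$ gives $U\times\prod_{v\in S'}B_v\subset\cR$, where $U$ is the image of $N^2\setminus\{0\}$ in $Y(k_\lambda)$. The set $U$ is open. So we may apply Proposition~\ref{prop:spread} at each place of $S'$ in turn, and obtain $U\times\prod_{v\in S'}Y(k_v)\subset\cR$. Taking closures completes the proof.
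\end{proof}

\subsection{Construction of the four points}

We reach $N_\infty$ by tripling and the other three submodules by the tangent construction.

\begin{lemma}\label{lem:triple}
The hypothesis of Lemma~\ref{lem:onepoint} holds for $N_\infty$, with $n=3$.
\end{lemma}

\begin{proof}
Take $t=-9$. Then $\ord(t)=4$ and $\epsilon=-108(1+t^3)$, so $\ord(\epsilon)=6$. Let $\mathbf b=\phi_t(\lambda)$. By Lemma~\ref{lem:tate}, this point has $\ord(\xi)=1$ and $\ord(\eta)=2$. Hence $\ord(W_0-\kappa)=3$ and $\ord(x_0)=-1$. So $(x_0^3+2)/2$ is not a square in $k_\lambda$, and $\mathbf b\in V(k_\lambda)\cap Z_\lambda$ by Lemma~\ref{lem:cyclic}.

At $[3]\mathbf b=\phi_t(\lambda^3)$, Lemma~\ref{lem:tate} gives $\xi=\lambda^3\xi_1$ and $\eta=\lambda^3\eta_1$ with $\xi_1,\eta_1\in\OO_\lambda$. Dividing \eqref{eq:cubic} by $27=-\lambda^6$ gives $\xi_1\eta_1\equiv-1\bmod\lambda$. The residue field is $\F_3$, so $\eta_1\equiv-\xi_1\not\equiv0\bmod\lambda$. Since $3\lambda^3/t=\lambda$, formula \eqref{eq:coords} yields
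\[
x_j\equiv\lambda(\omega^j\xi_1+\omega^{2j}\eta_1)\pmod{\lambda^6}\,.
\]
It follows that $\ord(x_0)\ge2$. Also $x_1-x_0\equiv\lambda(\omega-1)\bigl(\xi_1+(\omega+1)\eta_1\bigr)$, which has valuation $2$.

By Lemma~\ref{lem:M}, we have $[3]\mathbf b=[P_0,P_1]$ with $P_0,P_1\in M$, and \eqref{eq:ratio} gives $y_1/y_0\equiv1\bmod\lambda$. Lemma~\ref{lem:M}(1) now shows that $P_0\in\pm\lambda\tau+M_2$ and that $P_1-P_0$ generates $M_2$. So the span is $N_\infty$.
\end{proof}

\begin{lemma}\label{lem:double}
The hypothesis of Lemma~\ref{lem:onepoint} holds for $N_0$, $N_1$ and $N_{-1}$, with $n=-2$.
\end{lemma}

\begin{proof}
We first compute $[-2]$. Put $D_j=W_{j+1}-W_{j+2}$ and $D=D_0D_1D_2$. Where $D\ne0$, set $W_j'=W_jD_j^3/D$. We have the identities
\[
\sum_jW_jD_j^3=D\sum_jW_j\,,\qquad\sum_jD_j^3=3D\,.
\]
They give $\sum_jW_j'=3$ and $\sum_jW_j'/W_j=3$, while clearly $\prod_jW_j'=\kappa^2$. So $W'$ lies on $C_t$ and on the tangent at $W$. It differs from $W$ in general, and hence $W'=[-2]W$. With $\rho=\eta/\xi$ we have $D_j=3\lambda\omega^j\xi(1-\omega^j\rho)$, so
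\begin{equation}\label{eq:tangent}
\frac{W_j'}{W_j}=\frac{(1-\omega^j\rho)^3}{1-\rho^3}\,.
\end{equation}

Take $t=\lambda^3$. Given $\gamma\in1+3\OO_\lambda$, we look for a point $\mathbf b$ of $C_t$ with $\xi=t\gamma/3$ and $\rho=tr$. Equation \eqref{eq:cubic} becomes
\[
\gamma^2r=\frac{\gamma^3-4}{3}+\frac{t^3}{3}(\gamma^3r^3-4)\,.
\]
Since $\gamma^3\equiv1\bmod9$, Hensel's lemma gives a solution $r\in\OO_\lambda$ with $r\equiv-1\bmod3$. At this point $W_j=1+t\gamma\omega^j+t^2\gamma r\omega^{2j}$, and so $x_j\equiv\gamma\omega^j+t\gamma(r-\gamma)\omega^{2j}\bmod t^2$.

Let $x_j'$ denote the value of $x_j$ at $[-2]\mathbf b$. By \eqref{eq:tangent} we have $W_j/W_j'\equiv1+3tr\omega^j\bmod\lambda^8$. Therefore
\[
x_j'-x_j=\frac{\kappa}{tW_j}\left(1-\frac{W_j}{W_j'}\right)\equiv-3r\omega^j\pmod{\lambda^5}\,.
\]
Since $\gamma(r-\gamma)\equiv-2\bmod3$, we obtain
\begin{equation}\label{eq:digits}
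x_j\equiv\gamma\omega^j-2t\omega^{2j}\,,\qquad x_j'\equiv(\gamma-3r)\omega^j-2t\omega^{2j}\pmod{\lambda^5}\,.
\end{equation}

By Lemma~\ref{lem:M}, both points lie in $V(k_\lambda)$ and come from $M^2$. Write $\mathbf b=[P_0,P_1]$ and $[-2]\mathbf b=[P_0',P_1']$, choosing the signs so that $P_0$ and $P_0'$ lie in $\tau+M_1$. By \eqref{eq:digits}, both $\omega^{-1}x_1-x_0$ and $\omega^{-1}x_1'-x_0'$ are congruent to $-2t(\omega-1)$ modulo $\lambda^5$, so they have valuation $4$. In view of \eqref{eq:ratio} and Lemma~\ref{lem:M}(2), each of $\omega^{-1}P_1-P_0$ and $\omega^{-1}P_1'-P_0'$ generates $M_3$.

Now choose $\gamma=-5+2t+i\lambda^3$ with $i\in\{0,\pm1\}$. As $-3r\equiv3\bmod\lambda^4$, we have
\[
x_0\equiv-5\pmod{\lambda^3}\,,\qquad x_0'\equiv-2+i\lambda^3\pmod{\lambda^4}\,.
\]
We compare these with $x(\tau)=-2$, using Lemma~\ref{lem:M}(2). The first congruence shows that $P_0-\tau$ generates $M_1$. So $3P_0$ generates $M_3$, whence $P_1\in\OO_\lambda P_0$ and $\mathbf b\in Z_\lambda$. The second shows that $P_0'-\tau$ lies in $M_2$, and that it runs through the three classes of $M_2/M_3$ as $i$ varies. Thus the span $\OO_\lambda P_0'+M_3$ of $[-2]\mathbf b$ runs through $N_0$, $N_1$ and $N_{-1}$.
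\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Sigma}]
By \eqref{eq:Z} and Lemma~\ref{lem:four}, a point of $\Sigma$ either lies in $Z_\lambda$, or equals $[P,Q]$ with $P$ and $Q$ in the same one of $N_0$, $N_{\pm1}$, $N_\infty$. The first case is Theorem~\ref{thm:lines}. The second follows from Lemmas~\ref{lem:onepoint}, \ref{lem:triple} and~\ref{lem:double}.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:explicit}]
Global reciprocity gives (a)$\,\Rightarrow\,$(b), and Proposition~\ref{prop:brauer} gives (b)$\,\Rightarrow\,$(c). That proposition also shows that (c) is an open condition.

Suppose that $(\mathbf x_v)$ satisfies (c). Let $S$ be a finite set of finite places containing $\lambda$, and let $U_v\subset X(k_v)$ be an open neighbourhood of $\mathbf x_v$ for each $v\in S\cup\{\infty\}$. We must find a rational point lying in every $U_v$. Replacing the $U_v$ by nonempty open subsets, we may assume that they avoid the exceptional curves, so that they are open subsets of the spaces $Y(k_v)$, and that $U_\lambda\subset\Sigma$. Only finitely many points $[P,Q]\in Y(k_\lambda)$ have both $P$ and $Q$ of finite order, and we may assume that $U_\lambda$ contains none of them.

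By Theorem~\ref{thm:Sigma}, there is a point $[P,Q]\in Y(k)$ which lies in $U_v$ for all $v\in S$. At least one of $P$ and $Q$ has infinite order; say $P$ does. By continuity of the action of $\Mat_2(\Ohat)$, there is an integer $n\ge1$ such that $g[P,Q]\in U_v$ for all $v\in S$ and all $g\in1+n\Mat_2(\OO)$.

The closure of $n\OO P$ in $E(\C)$ is a Lie subgroup of positive dimension whose tangent space is stable under $\omega$. So it is all of $E(\C)$. The points $g(P,Q)$ include the coset $(P,Q)+(n\OO P)^2$, and are therefore dense in $E(\C)^2$. Hence $g$ can be chosen so that the rational point $g[P,Q]$ also lies in $U_\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The equality $\overline{X(k)}=X(\A_k)^{\Br}$ is part of Theorem~\ref{thm:explicit}. This set is nonempty because $[0,\tau]$ is a smooth rational point of $Y$. It is not all of $X(\A_k)$ because $e\wedge\tau\ne0$, so that the smooth point $[e,\tau]\in Y(k_\lambda)$ lies outside $\Sigma$.
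\end{proof}

\end{document}
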